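\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bM}{\boldsymbol{M}}
\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Sharp Eigenvalue Bounds for Random Matrices with Two Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
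Mohanty and Rajaraman used Jensen's formula to bound spectral radii of random matrices, up to constant factors and with constant probability. For matrices with independent entries we obtain the sharp constants, prove high-probability statements, and remove the fourth moment hypothesis. Let the entries of $\bM$ be centered with variance at most $\frac1n$, with laws that may depend on $n$.
\begin{enumerate}[label=(\roman*)]
\item If $\bM$ is Hermitian, its nonbacktracking matrix $B_{\bM}$ has in expectation at most $6/\eps^3$ eigenvalues of modulus at least $1+\eps$, and $\E\rho(B_{\bM})^6\le112$. The radius $1$ and the order of the moment are optimal.
\item If $\bM$ is Hermitian, then $\rho(\bM)\le2\max\{1,\max_i\|\bM_i\|_2\}+o(1)$ with high probability. The constant $2$ is optimal.
\item If polynomially large entries carry a vanishing share of the variance, then with high probability the eigenvalues of $B_{\bM}$ outside the unit disk are, up to $o(1)$, the roots of the weights of the cycles of $\bM$. The same holds for $\bM$ itself when all its entries are independent. For such matrices this yields an exact criterion for the absence of outliers and the best possible tail bound.
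\end{enumerate}
The main new tool is an approximate inverse of $I-zB_{\bM}$ built from self-avoiding paths.
\end{abstract}

\section{Introduction}

Write $\spec(M)$ for the multiset of eigenvalues of a matrix $M$, and $\rho(M)$ for their largest modulus. Mohanty and Rajaraman \cite{MR25}, inspired by Bencs, Liu, and Regts \cite{BLR25}, showed that Jensen's formula turns a bound on $\E|\det(I-z\bM)|^2$ into a bound on the spectral radius of a random matrix $\bM$. For Hermitian matrices they apply this to the \emph{nonbacktracking matrix}, which is indexed by the directed edges of the complete graph on $[n]$:
\[
B_M[ij,k\ell]=M_{k\ell}\cdot\one\{j=k,\ i\ne\ell\}.
\]
An entry of $M$ can occur twice in a monomial of $\det(I-zB_M)$. Their computation therefore needs fourth moments, and it is carried out only for $|z|$ below a small constant.

They remark that one may first multiply the determinant by a well-chosen holomorphic function. We construct a multiplier for which the product equals $\det(I-\sum_{k\ge3}z^kK_k)$, where every entry of every matrix $K_k$ is \emph{multilinear} in the entries of $M$. This leads to the deterministic inequality
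\begin{equation}\label{eq:core}
\sum_{\lambda\in\spec(B_M)}\log_+\frac{|\lambda|}{\tau}\ \le\ \frac12\sum_{k\ge3}\tau^{-2k}\|K_k\|_F^2\qquad(\tau>0).
\end{equation}
The expectation of the right-hand side involves only variances, and it is bounded independently of $n$ for every $\tau>1$.

Throughout, $\kappa\ge1$ is fixed, and $\bM$ is a random $n\times n$ complex matrix with zero diagonal and centered entries, whose variances $s_{ij}=\E|\bM_{ij}|^2$ satisfy
\begin{equation}\label{eq:var}
s_{ij}\le\frac\kappa n\qquad\text{and}\qquad\sum_js_{ij}\le1 .
\end{equation}
We call $\bM$ a \emph{Girko matrix} if its entries are independent. We call it a \emph{Wigner matrix} if it is Hermitian with independent entries above the diagonal. The non-asymptotic Girko and Wigner matrices of \cite{MR25} satisfy \eqref{eq:var} with $\kappa=1$. We do not impose their condition $\E|\bM_{ij}|^4\le\frac1n$.

\parhead{Matrices with independent entries.}
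It is asked in \cite{MR25} when constant-probability bounds can be upgraded to high probability. Our answer is phrased in terms of cycles.

A \emph{cycle} is a directed simple cycle on $[n]$, of length at least $2$ in the Girko case and at least $3$ in the Wigner case. Its weight $M_C$ is the product of the entries along it. Let $\cyc(M)$ be the multiset containing, for each cycle $C$, the $|C|$ solutions of $\lambda^{|C|}=M_C$, and put $\rho_{\cyc}(M)=\max_C|M_C|^{1/|C|}$. Two multisets are \emph{$\eps$-close} if there is a partial matching between them in which matched points are within distance $\eps$ and all unmatched points have modulus at most $1+\eps$. Finally, a sequence of random matrices indexed by $n$ is \emph{tame} if
\[
\frac1n\sum_{i,j}\E\big[|\bM_{ij}|^2\,\one\{|\bM_{ij}|>n^\delta\}\big]\to0\qquad\text{for every }\delta>0 .
\]
This is a weak requirement, since the standard deviation of an entry is $O(n^{-1/2})$.

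\begin{theorem}\label{thm:girko}
Let $\bM$ be a Girko matrix.
\begin{enumerate}[label=(\alph*)]
\item $\E\rho(\bM)^4$ is bounded by a constant depending only on $\kappa$.
\item Along a tame sequence, for every $\eps>0$, $\spec(\bM)$ and $\cyc(\bM)$ are $\eps$-close with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof of (b) follows the strategy of Bordenave, Chafa\"i, and Garc\'ia-Zelada \cite{BCG22}, who combined tightness of $\det(I-z\bM)$ with an analysis of its coefficients. They treat i.i.d.\ entries with a fixed law, and Hachem and Louvaris \cite{HL25} allow a variance profile. In those settings there are no outliers. Coste \cite{Cos23} treated sparse Bernoulli matrices, for which the limiting function is governed by cycle counts. Part (b) allows laws that vary with $i$, $j$, and $n$.
\end{remark}

\parhead{Hermitian matrices.}
Our main result is the following.

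\begin{theorem}\label{thm:wigner}
Let $\bM$ be a Wigner matrix.
\begin{enumerate}[label=(\alph*)]
\item For all $n$, all $\tau>1$, and all $\eps>0$,
\[
\E\sum_{\lambda\in\spec(B_{\bM})}\log_+\frac{|\lambda|}\tau\le\frac{3\kappa}{\tau^2(\tau^2-1)^2},
\qquad
\E\,\big|\{\lambda\in\spec(B_{\bM}):|\lambda|\ge1+\eps\}\big|\le\frac{6\kappa}{\eps^3}.
\]
\item For all $n$, $\E\rho(B_{\bM})^6\le64+48\kappa$.
\item Along a tame sequence, for every $\eps>0$, $\spec(B_{\bM})$ and $\cyc(\bM)$ are $\eps$-close with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

Below, $o_P(1)$ denotes a sequence tending to $0$ in probability, and $O_P(1)$ denotes a tight sequence.

\begin{corollary}\label{cor:whp}
Consider a tame sequence. Let $\bZ=\bM$ in the Girko case and $\bZ=B_{\bM}$ in the Wigner case.
\begin{enumerate}[label=(\alph*)]
\item $\max\{1,\rho(\bZ)\}=\max\{1,\rho_{\cyc}(\bM)\}+o_P(1)$. In particular, $\rho(\bZ)\le1+o_P(1)$ if and only if $\rho_{\cyc}(\bM)\le1+o_P(1)$.
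\item Let $t\ge1$, and suppose that $\frac1n\sum_{i,j}\E[|\bM_{ij}|^2\one\{|\bM_{ij}|>t\}]\to0$, which already implies tameness. Then $\rho(\bZ)\le t+o_P(1)$.
\item For every $t>1$,
\[
\liminf_{n\to\infty}\Pr[\rho(\bZ)\le t]\ge
\begin{cases}
\exp\big(-\kappa\sum_{k\ge2}t^{-2k}/k\big)&\text{in the Girko case,}\\[2pt]
\exp\big(-\kappa\sum_{k\ge3}t^{-2k}/(2k)\big)&\text{in the Wigner case.}
\end{cases}
\]
For $\kappa=1$, both bounds are best possible at every $t$.
\end{enumerate}
\end{corollary}

\begin{remark}
The corresponding result of \cite{MR25} is $\E\rho(B_{\bM})^2=O(1)$, under the fourth moment condition. Earlier results with the sharp radius use the trace method and restrict the size of the entries. Benaych-Georges, Bordenave, and Knowles \cite{BGBK20} assume \eqref{eq:var} and $|\bM_{ij}|\le1/q$, and obtain radius $1+O(1/q)$ for large $q$. Bordenave, Lelarge, and Massouli\'e \cite{BLM18} treat graphs of constant average degree. Stephan and Massouli\'e \cite{SM22} treat graphs of degree $n^{o(1)}$ with bounded weights, and obtain a bound of the form in Corollary~\ref{cor:whp}(b). The last two papers also handle uncentered matrices, and \cite{BGBK20,SM22} give explicit failure probabilities. We do neither.

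Corollary~\ref{cor:whp}(b) with $t=1$ covers centered and normalized Erd\H{o}s--R\'enyi graphs of every average degree $d\ge1$. It also covers entries distributed as $\boldsymbol X/\sqrt n$ for any fixed centered $\boldsymbol X$ of variance $1$, which gives a nonbacktracking analogue of the upper bound of \cite{BCG22}.
\end{remark}

\begin{remark}[On tightness]
The radius $1$ cannot be lowered. If the entries are $\pm n^{-1/2}$, Lemma~\ref{lem:ib} shows that for each $\mu\in\spec(\bM)$ both roots of $\lambda^2-\mu\lambda+1-\frac2n$ are eigenvalues of $B_{\bM}$. So at least $n$ eigenvalues have modulus at least $\sqrt{1-2/n}$.

The moments of order $4$ and $6$ cannot be raised. Indeed, $\rho(\bM)^2=|\bM_{12}\bM_{21}|$ when $n=2$, and $\rho(B_{\bM})^3=|\bM_{12}\bM_{23}\bM_{31}|$ when $n=3$. Theorem~\ref{thm:wigner}(c) fails without tameness; see Proposition~\ref{prop:wild}.

We do not know the optimal power of $\eps$ in Theorem~\ref{thm:wigner}(a). For tame sequences and $n\to\infty$ the right order is $1/\eps$. By \eqref{eq:cycles} below, $\cyc(\bM)$ has in expectation at most $\kappa/(2\eps)$ points of modulus at least $1+\eps$, and the example in the proof of Corollary~\ref{cor:whp} attains this order.
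\end{remark}

\parhead{The norm of a Wigner matrix.}
Let $\bM_i$ be the $i$-th row of $\bM$. The bound of \cite{MR25} is $\rho(\bM)\le C(\eps)(1+\max_i\|\bM_i\|_2)$ with probability $1-\eps$. We obtain the optimal constant with high probability, and here tameness is not needed.

\begin{theorem}\label{thm:norm}
Fix $\eps>0$. Let $\bM$ be any Wigner matrix, and let $D$ be the diagonal matrix with $D_{ii}=\|\bM_i\|_2^2$. With probability $1-o(1)$, uniformly in the law of $\bM$,
\[
\pm\bM\preceq(t+\eps)I+D/t\qquad\text{for all }t\ge1 .
\]
On this event, for every $k$, the $k$-th largest eigenvalue of $\pm\bM$ is at most $2\max\{1,R_k\}+\eps$, where $R_k$ is the $k$-th largest row norm. In particular,
\[
\rho(\bM)\le2\max\big\{1,\ \max_i\|\bM_i\|_2\big\}+\eps .
\]
\end{theorem}

\begin{remark}
The constant $2$ is optimal by the semicircle law. For i.i.d.\ entries, comparison of the norm with row and column norms up to a constant goes back to Seginer \cite{Seg00}. The constant $2+O(1/q)$ was obtained in \cite{BGBK20} for entries bounded by $1/q$. Finer asymptotics are known for Erd\H{o}s--R\'enyi graphs of growing degree \cite{ADK21} and for sparsified matrices with bounded i.i.d.\ entries \cite{TY21}. An operator inequality of the above type is a key step in \cite{ADK21}.
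\end{remark}

We do not revisit random regular graphs, the third setting of \cite{MR25}, where sharp results are available \cite{Fri08,HMY24}.

\parhead{Organization.}
Section~\ref{sec:complex} collects the analytic tools. Section~\ref{sec:girko} gives moment estimates common to both ensembles and proves Theorem~\ref{thm:girko}. Section~\ref{sec:nb} constructs the matrices $K_k$ and proves \eqref{eq:core}. Section~\ref{sec:wigner} proves Theorem~\ref{thm:wigner} and Corollary~\ref{cor:whp}, and Section~\ref{sec:norm} proves Theorem~\ref{thm:norm}. Implicit constants may depend on $\kappa$ and on parameters declared fixed, but never on $n$.

\section{Complex analytic tools}\label{sec:complex}

We use Jensen's formula in the following form. The multiplier $g$ is allowed to vanish.

\begin{lemma}\label{lem:jensen}
Let $F(z)=g(z)\det(I-zB)$, where $g$ is entire and $g(0)=1$. For $\tau>0$ and $\theta$ uniform in $[0,2\pi]$,
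\[
\sum_{\lambda\in\spec(B)}\log_+\frac{|\lambda|}\tau\le\E_\theta\log|F(e^{\mathrm i\theta}/\tau)| .
\]
\end{lemma}
\begin{proof}
By Jensen's formula \cite{Ahl79}, the right-hand side is the sum of $\log_+\frac1{\tau|z|}$ over the zeros $z$ of $F$. These include the reciprocals of the nonzero eigenvalues of $B$, with multiplicity.
\end{proof}

Next come Carleman's classical inequalities for the regularized determinant; see \cite{Sim05}.

\begin{lemma}\label{lem:carleman}
For a square matrix $K$, let $\Delta=\det(I-K)e^{\tr K}$. Then $|\Delta|\le e^{\|K\|_F^2/2}$. If $\Delta\ne0$, then $\|(I-K)^{-1}\|\le e^{(1+\|K\|_F^2)/2}/|\Delta|$.
\end{lemma}
\begin{proof}
The singular values $\sigma_i$ of $I-K$ satisfy $\sum_i(\sigma_i^2-1)=\|K\|_F^2-2\operatorname{Re}\tr K$. Multiply the inequalities $\sigma_i\le e^{(\sigma_i^2-1)/2}$ over all $i$ for the first claim, and over all but the smallest $\sigma_i$ for the second.
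\end{proof}

The last two lemmas will be used to locate outliers.

\begin{lemma}\label{lem:compare}
For all $0<r<r'$, $\Xi\ge1$, and $\delta>0$, there is an integer $q$ with the following property. Let $F$ and $\Pi$ be holomorphic and bounded by $\Xi$ on $|z|<r'$, with $F(0)=\Pi(0)=1$. Suppose that the first $q$ Taylor coefficients at $0$ of $\log F-\log\Pi$ have modulus at most $1/q$. Then for every $\alpha\in[0,1]$, each zero of $(1-\alpha)\Pi+\alpha F$ in $|z|\le r$ is at distance less than $\delta$ from a zero of $\Pi$ in $|z|<r'$.
\end{lemma}
\begin{proof}
Otherwise, take a counterexample $F_q,\Pi_q,\alpha_q$ with offending zero $z_q$ for every $q$. By Montel's theorem, along a subsequence $F_q\to F$ and $\Pi_q\to\Pi$ locally uniformly, and $z_q\to z$. The logarithms of $F$ and $\Pi$ have the same Taylor series at $0$. Hence $F=\Pi$, and so $\Pi(z)=0$. Since $\Pi(0)=1$, Hurwitz's theorem gives zeros of $\Pi_q$ converging to $z$, a contradiction.
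\end{proof}

\begin{lemma}\label{lem:match}
For all $\eps>0$, $r>\frac1{1+\eps}$, and $\ell\ge1$, there is $\delta>0$ with the following property. Let $(f_\alpha)_{\alpha\in[0,1]}$ be a continuous family of entire functions with $f_\alpha(0)=1$. Let $\Omega$ be a union of at most $\ell$ open disks of radius $\delta$ whose centers have modulus at least $r/\ell$. If $\Omega$ contains all zeros in $|z|\le r$ of all the $f_\alpha$, then the reciprocals of the zeros of $f_0$ and those of $f_1$ are $\eps$-close.
\end{lemma}
\begin{proof}
Each component of $\Omega$ has diameter at most $2\ell\delta$. For small $\delta$, a component that meets $|z|\le\frac1{1+\eps}$ has its closure inside $|z|<r$, so no $f_\alpha$ vanishes on its boundary. By Rouch\'e's theorem, the number of zeros of $f_\alpha$ in it does not depend on $\alpha$. Match the zeros of $f_0$ and $f_1$ within each such component. The reciprocals of matched zeros differ by at most $2\ell\delta/(r/\ell-\delta)^2$, which is at most $\eps$ for small $\delta$.
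\end{proof}

\section{Outliers of Girko matrices}\label{sec:girko}

We begin with estimates that apply to both ensembles. In counting arguments, an \emph{edge} is an ordered pair in the Girko case and an unordered pair in the Wigner case, so that distinct edges carry independent entries. For a walk $\gamma=(i_0,\dots,i_k)$ of length $|\gamma|=k$, let $M_\gamma$ and $s_\gamma$ be the products of the entries and of the variances along $\gamma$.

\parhead{Orthogonality.}
Products of entries over different edge sets are orthogonal. Consider a family of walks without repeated edges, in which at most $m$ walks share any one edge set. For deterministic vectors $c_\gamma$, Cauchy--Schwarz gives
\begin{equation}\label{eq:orth}
\E\Big\|\sum_\gamma\bM_\gamma c_\gamma\Big\|_2^2\le m\sum_\gamma\|c_\gamma\|_2^2\,\E|\bM_\gamma|^2 .
\end{equation}
By \eqref{eq:var}, the sum of $s_\gamma$ over all walks with a given length and starting point is at most $1$. Bounding the last step of a cycle by $\kappa/n$, we get
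\begin{equation}\label{eq:cycles}
\sum_{|C|=k}s_C\le\frac\kappa k,
\qquad\text{and hence}\qquad
\prod_C\big(1+x^{|C|}s_C\big)\le(1-x)^{-\kappa}\quad(0\le x<1).
\end{equation}

\parhead{Heavy cycles.}
Given $\eps$, fix $\frac1{1+\eps}<r<r'<1$. Call a cycle $C$ \emph{heavy} if $r'^{|C|}|\bM_C|>1$, that is, if the zeros of $1-z^{|C|}\bM_C$ lie in $|z|<r'$. For an integer $\ell\ge1$, consider the event
\[
\mathcal E_\ell=\Big\{\sum_C|C|\,r'^{2|C|}|\bM_C|^2\le\ell\Big\}.
\]
By \eqref{eq:cycles} and Markov's inequality, it has probability $1-O(1/\ell)$. On $\mathcal E_\ell$, the heavy cycles have total length at most $\ell$, their weights have modulus at most $\ell r'^{-\ell}$, and the associated zeros have modulus at least $r/\ell$.

\parhead{Truncation.}
For a tame sequence, a diagonal argument gives $T=n^{o(1)}$ with $T\ge1$ such that
\[
s''_{ij}:=\E\big[|\bM_{ij}|^2\one\{|\bM_{ij}|>T\}\big]
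\qquad\text{satisfies}\qquad
\eta:=\frac1n\sum_{i,j}s''_{ij}\to0 .
\]
Let $\bM'_{ij}$ be $\bM_{ij}\one\{|\bM_{ij}|\le T\}$ minus its mean. Then $|\bM'_{ij}|\le2T$, $\E|\bM'_{ij}|^2\le s_{ij}$, and $\E|\bM_{ij}-\bM'_{ij}|^2\le s''_{ij}$. For a set $\gamma$ of $k$ distinct edges, telescoping gives
\begin{equation}\label{eq:trunc}
\E|\bM_\gamma-\bM'_\gamma|^2\le k\sum_{e\in\gamma}s''_e\prod_{f\in\gamma\setminus e}s_f .
\end{equation}
Summed over all copies $\gamma$ of a fixed graph with $k$ edges and $k$ vertices, the right-hand side is $O(n\eta\cdot n^{k-2}(\kappa/n)^{k-1})=O(\eta)$. The differences $\bM_\gamma-\bM'_\gamma$ are also orthogonal for different edge sets, so \eqref{eq:orth} applies to them.

After truncation, walks containing more than one cycle are negligible. The set $A$ in the next lemma is empty until Section~\ref{sec:wigner}.

\begin{lemma}\label{lem:tangle}
Fix $q$ and $\ell$. Let $A$ be a set of at most $\ell$ edges forming vertex-disjoint cycles, and replace the entries of $\bM'$ on $A$ by constants of modulus at most $T$. Let $\mathcal W$ be a deterministic collection of walks of length $q$, with bounded multiplicities, each having more distinct edges than distinct vertices. Then
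\[
\E\Big|\sum_{\omega\in\mathcal W}\bM'_\omega\Big|^2=O(T^{2q}/n)=o(1).
\]
\end{lemma}
\begin{proof}
Let $G$ be the union of two walks $\omega,\omega'\in\mathcal W$. The expectation $\E\bM'_\omega\overline{\bM'_{\omega'}}$ vanishes unless each edge of $G\setminus A$ is used at least twice. In that case its modulus is at most $(2T)^{2q}(\kappa/n)^{e(G\setminus A)}$.

Every component of $G$ contains $\omega$ or $\omega'$, so $G$ has more edges than vertices. Since $A$ has maximum degree $2$, at least $e(G\cap A)$ vertices of $G$ lie on $A$. Hence at most $e(G\setminus A)-1$ vertices of $G$ lie off $A$. Up to relabeling these vertices there are $O(1)$ pairs $(\omega,\omega')$, and each has at most $n^{e(G\setminus A)-1}$ labelings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:girko}]
Write $\det(I-z\bM)=1+\sum_{k\ge2}c_kz^k$. The coefficient $c_k$ is a signed sum of weights of families of vertex-disjoint cycles with total length $k$. As in \cite{BCG22,MR25}, orthogonality and \eqref{eq:cycles} give
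\begin{equation}\label{eq:ck}
\E|c_k|^2\le x^{-k}(1-x)^{-\kappa}\qquad(0<x<1).
\end{equation}
If $\rho(\bM)\ge2$, evaluating the determinant at the reciprocal of an eigenvalue of largest modulus gives $\rho(\bM)^2\le\sum_{k\ge2}2^{2-k}|c_k|$. Part (a) follows from \eqref{eq:ck} with $x=\frac12$.

For (b), put $u_C=z^{|C|}\bM_C$ and
\[
F(z)=\det(I-z\bM)\,e^{\sum_Cu_C},\qquad\Pi(z)=\prod_C(1-u_C)e^{u_C}.
\]
By \eqref{eq:orth}, \eqref{eq:cycles}, \eqref{eq:ck}, and the bound $|(1-u)e^u|\le e^{|u|^2/2}$, the suprema of $|F|$ and $|\Pi|$ on $|z|\le r'$ are $O_P(1)$.

Fix $q$, and expand $\log\det(I-z\bM)=-\sum_jz^j\tr(\bM^j)/j$ into closed walks. The walks that wind around a single cycle contribute $\sum_C\log(1-u_C)$. Thus the coefficient of $z^q$ in $\log\Pi-\log F$ is $\frac1q\sum_\omega\bM_\omega$, where $\omega$ runs over the closed walks of length $q$ with more distinct edges than vertices.

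This coefficient is also a fixed polynomial in the $c_k$ and the power sums $\sum_{|C|=k}\bM_C^m$ with $k,m\le q$. Each of these is $O_P(1)$, and by \eqref{eq:trunc} each changes by $o_P(1)$ when $\bM$ is replaced by $\bM'$. For $c_k$ and for $m=1$ this uses orthogonality. For $m\ge2$ it uses that the power sum is Lipschitz on bounded subsets of $\ell^2$. By Lemma~\ref{lem:tangle}, the coefficient is therefore $o_P(1)$.

Now fix $\ell$ and take $\delta$ from Lemma~\ref{lem:match}. By Lemma~\ref{lem:compare}, with probability $1-o(1)$, all zeros in $|z|\le r$ of all the functions $f_\alpha=(1-\alpha)\Pi+\alpha F$ are within $\delta$ of zeros coming from heavy cycles. If $\mathcal E_\ell$ also holds, Lemma~\ref{lem:match} shows that $\cyc(\bM)$ and $\spec(\bM)$ are $\eps$-close. Let $n\to\infty$ and then $\ell\to\infty$.
\end{proof}

\section{An approximate inverse for the nonbacktracking matrix}\label{sec:nb}

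This section is deterministic. Let $\vec E$ be the set of directed edges of the complete graph. Define the matrices
\[
U[ij,k]=\one\{j=k\},\qquad V[k,ij]=\one\{k=i\},\qquad J[ij,k\ell]=\one\{k\ell=ji\},
\]
and let $W$ be diagonal with $W[ij,ij]=M_{ij}$. The unweighted nonbacktracking matrix factors through $\C^n\oplus\C^{\vec E}$ as
\[
N=UV-J=XY,\qquad X=\begin{pmatrix}U&-J\end{pmatrix},\qquad Y=\begin{pmatrix}V\\I\end{pmatrix}.
\]
We have $B_M=NW$, so $\det(I-zB_M)=\det(I-zWN)$.

The inverse of $I-zWN$ is a sum over nonbacktracking walks. We approximate it by stopping each walk at its first self-intersection. Matrices that count self-avoiding paths were used for spectral purposes by Massouli\'e \cite{Mas14}; here we sum over paths of all lengths.

\begin{definition}
A walk $(i_0,\dots,i_k)$ with $k\ge1$ is a \emph{path} if its vertices are distinct. It is a \emph{lasso} if $i_0,\dots,i_{k-1}$ are distinct and $i_k=i_j$ for some $j\le k-3$. A lasso consists of a \emph{stem} $(i_0,\dots,i_j)$, possibly of length $0$, followed by a \emph{loop}.

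For $e,f\in\vec E$, let $Q(z)[e,f]$ be the sum of $z^{|\gamma|}M_\gamma$ over paths with first step $e$ and last step $f$. Let $L(z)[e,f]$ be the same sum over lassos. Set
\[
K(z)=YL(z)X=\sum_{k\ge3}z^kK_k,\qquad P(z)=YQ(z)X=\sum_{k\ge1}z^kP_k,
\]
and $F_M(z)=\det(I-K(z))\,e^{\tr K(z)}$.
\end{definition}

In terms of the standard basis vectors $\delta_i$ and $\delta_{ij}$ of $\C^n\oplus\C^{\vec E}$,
\begin{equation}\label{eq:Kk}
K_k=\sum_{\text{lassos }\gamma,\ |\gamma|=k}M_\gamma\,y_\gamma x_\gamma^\top,
\qquad y_\gamma=\delta_{i_0}+\delta_{i_0i_1},\quad x_\gamma=\delta_{i_k}-\delta_{i_ki_{k-1}} .
\end{equation}
The matrix $P_k$ is the same sum over paths. We will also need the $n\times n$ matrix
\[
\Gamma_M(z)=V(I-zWN)^{-1}zWU .
\]
For small $z$, its $(i,j)$ entry is the sum of $z^{|\gamma|}M_\gamma$ over nonbacktracking walks of positive length from $i$ to $j$.

\begin{lemma}\label{lem:identity}
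We have $F_M(z)=g(z)\det(I-zB_M)$ for an entire function $g$ with $g(0)=1$. If $F_M(z)\ne0$, then $\Gamma_M(z)$ is the upper left $n\times n$ block of $(I-K(z))^{-1}(K(z)+P(z))$.
\end{lemma}
\begin{proof}
Extending a path by one nonbacktracking step produces a path or a lasso. Every lasso, and every path of length at least $2$, arises in this way exactly once. The paths of length $1$ are counted by $zW$. Hence $(I+QN)zW=Q+L$, and so
\[
(I+QN)(I-zWN)=I-LN .
\]
Since $\det(I-LXY)=\det(I-YLX)$, the first claim holds with $g=\det(I+QN)e^{\tr K}$.

If $F_M(z)\ne0$, the two identities give $(I-zWN)^{-1}zW=(I-LN)^{-1}(Q+L)$. Multiply by $Y$ on the left and by $X$ on the right, and use $Y(I-LXY)^{-1}=(I-K)^{-1}Y$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:core}]
By Lemmas~\ref{lem:jensen}, \ref{lem:carleman}, and \ref{lem:identity}, the left-hand side is at most $\frac12\E_\theta\|K(e^{\mathrm i\theta}/\tau)\|_F^2$. Apply Parseval's identity.
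\end{proof}

To pass from $B_M$ back to $M$ we use the weighted Ihara--Bass formula \cite{WF09,BGBK20}. For $|w|<1$, let
\[
h(w)=\frac1{1-|w|^2}\begin{pmatrix}|w|^2&-w\\-\bar w&|w|^2\end{pmatrix}.
\]
For Hermitian $M$ with zero diagonal and all $|M_{ij}|<1$, let $H(M)=I+\sum_{i<j}h(M_{ij})$, where $h(M_{ij})$ is placed in rows and columns $i,j$.

\begin{lemma}\label{lem:ib}
For such $M$, we have $\det(I-B_M)=\det H(M)\prod_{i<j}(1-|M_{ij}|^2)$. If $\rho(B_M)<1$, then $H(M)\succ0$ and $H(M)^{-1}=I+\Gamma_M(1)$.
\end{lemma}
\begin{proof}
The matrix $I+WJ$ is a direct sum of $2\times2$ blocks with determinants $1-|M_{ij}|^2$. Put $S=(I+WJ)^{-1}WU$, so that $I-WN=(I+WJ)(I-SV)$. Inverting the blocks gives
\[
(Sv)_{ij}=\frac{M_{ij}v_j-|M_{ij}|^2v_i}{1-|M_{ij}|^2},
\]
and therefore $I-VS=H(M)$. This proves the determinant formula. It also gives $\Gamma_M(1)=V(I-SV)^{-1}S=H(M)^{-1}-I$. If $\rho(B_M)<1$, then $H(zM)$ is Hermitian and invertible for all $z\in[0,1]$. Since $H(0)=I$, it stays positive definite.
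\end{proof}

\section{Sharp bounds for the nonbacktracking matrix}\label{sec:wigner}

From now on $\bM$ is a Wigner matrix. A lasso of length $k$ is a path of length $k-1$ followed by one of $k-2$ possible steps. So for every $i$, \eqref{eq:var} gives
\begin{equation}\label{eq:lassos}
\sum_{\text{lassos }\gamma:\ |\gamma|=k,\ i_0=i}s_\gamma\le\frac{\kappa(k-2)}n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:wigner}(a) and (b)]
By \eqref{eq:Kk},
\[
\E\|K_k\|_F^2=\sum_{\gamma,\gamma'}\E\big[\bM_\gamma\overline{\bM_{\gamma'}}\big]\,\langle y_\gamma,y_{\gamma'}\rangle\langle x_\gamma,x_{\gamma'}\rangle .
\]
A lasso uses each undirected edge at most once. So a term vanishes unless $\gamma$ and $\gamma'$ have the same edge set and the same starting vertex. In that case $\gamma'$ is either $\gamma$, or $\gamma$ with its loop reversed. The first choice contributes $4s_\gamma$. For the second, the last steps differ, so $\langle x_\gamma,x_{\gamma'}\rangle=1$ and the contribution has modulus at most $2s_\gamma$. By \eqref{eq:lassos},
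\begin{equation}\label{eq:frob}
\E\|K_k\|_F^2\le6\kappa(k-2).
\end{equation}
Inserting this in \eqref{eq:core} gives the bound $3\kappa\sum_{k\ge3}(k-2)\tau^{-2k}=3\kappa\tau^{-2}(\tau^2-1)^{-2}$. When $\tau^2=1+\eps$, each eigenvalue of modulus at least $1+\eps$ contributes at least $\frac12\log(1+\eps)\ge\frac\eps{2(1+\eps)}$. This proves (a).

Suppose that $\rho=\rho(B_{\bM})\ge2$, and let $\lambda$ be an eigenvalue of modulus $\rho$. By Lemma~\ref{lem:identity}, $I-K(1/\lambda)$ is singular. Hence
\[
1\le\|K(1/\lambda)\|_F\le\rho^{-3}\sum_{j\ge0}2^{-j}\|K_{j+3}\|_F .
\]
By Cauchy--Schwarz and \eqref{eq:frob}, $\E\rho^6\le64+2\sum_{j\ge0}2^{-j}\cdot6\kappa(j+1)=64+48\kappa$.
\end{proof}

For part (c), we compare $F_M$ with
\[
\Pi_M(z)=\prod_C\Big((1-z^{|C|}M_C)\,e^{z^{|C|}M_C}\Big)^{|C|}.
\]
This comparison says where outliers can be. It does not count them, because some zeros of $F_M$ belong to the multiplier $g$. To count them, we freeze the heavy cycles and shrink all other entries to zero. We work with a tame sequence, and take $T$, $s''$, and $\eta$ from Section~\ref{sec:girko}.

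\begin{definition}
Fix $\ell$ and $\Lambda$. A \emph{planting} is a set $A$ of at most $\ell$ undirected edges forming vertex-disjoint cycles, together with values for the entries on $A$, subject to three conditions:
\begin{itemize}
\item $|M_e|\le T$ for every $e\in A$;
\item $|M_C|\le\Lambda$ for every cycle $C$ of $A$;
\item $\sum_js''_{ij}\le\sqrt\eta$ for every vertex $i$ of $A$.
\end{itemize}
For $\alpha\in[0,1]$, let $M^{(\alpha)}$ equal $M$ on $A$ and $\alpha M$ off $A$.
\end{definition}

\begin{proposition}\label{prop:planted}
Fix $\ell$, $\Lambda$, $\delta>0$, and $0<r<r'<1$. Conditionally on a planting, and uniformly over plantings, the following hold.
\begin{enumerate}[label=(\alph*)]
\item The matrices $K^{(\alpha)}(z)$ associated with $\bM^{(\alpha)}$ satisfy $\sup_{\alpha}\sup_{|z|\le r'}\|K^{(\alpha)}(z)\|_F=O_P(1)$.
\item With probability $1-o(1)$, for all $\alpha\in[0,1]$, each zero of $F_{\bM^{(\alpha)}}$ in $|z|\le r$ is at distance less than $\delta$ from a zero of $\Pi_{\bM^{(\alpha)}}$ in $|z|<r'$.
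\end{enumerate}
\end{proposition}
\begin{proof}
All expectations are conditional on the planting, and we assume $n\ge\kappa$.

\emph{Step 1: tightness.} We bound $\sum_\gamma\E|\bM_\gamma|^2$ over lassos of length $k$, in three classes.
\begin{enumerate}[label=(\Roman*)]
\item Lassos with no edge in $A$ contribute at most $\kappa k$, by \eqref{eq:lassos}.
\item Lassos whose loop is a cycle of $A$, and whose stem has no edge in $A$, contribute at most $2\ell\Lambda^2$. Indeed, there are at most $2\ell$ loops, and for each loop the stems have total variance at most $1$.
\item The remaining lassos contribute at most $k(k+1)^\ell T^{2\ell}\kappa/n$.
\end{enumerate}
To prove (III), fix the length of the stem, and for each vertex of $A$ fix its position among $i_0,\dots,i_{k-1}$, if any. There are at most $k(k+1)^\ell$ choices. Suppose that $p$ vertices and $p'\ge1$ edges of the lasso belong to $A$. They form a graph of maximum degree at most $2$, so $p'\le p$. Equality would force this graph to be the loop, which is class (II). Hence $p'<p$.

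Choose a forest of $k-p$ edges of the lasso that joins each of the other $k-p$ vertices to a vertex of $A$. None of its edges lies in $A$. Bound the $p'$ planted factors by $T^2$ each. Bound the $p-p'\ge1$ variances outside the forest by $\kappa/n$ each. Summing over the free labels from the leaves inward, the forest contributes at most $1$. This proves (III).

The three classes together contribute $O(k^{\ell+1})$. Now write $K_k^{(\alpha)}=\sum_{j\le\min\{\ell,k\}}\alpha^{k-j}K_{k,j}$, where $K_{k,j}$ collects the lassos with $j$ edges in $A$. At most $2^\ell\cdot2k$ lassos share a given set of edges off $A$. So \eqref{eq:orth}, applied to these edge sets, gives $\E\|K_{k,j}\|_F^2=O(k^{\ell+2})$. Thus $\sum_{k,j}r'^k\|K_{k,j}\|_F=O_P(1)$, which proves (a).

Each cycle $C$ is the loop of $|C|$ lassos with trivial stem, so also $\sum_C|C|r'^{2|C|}|\bM_C|^2=O_P(1)$. By Lemma~\ref{lem:carleman}, the suprema of $|F_{\bM^{(\alpha)}}|$ and $|\Pi_{\bM^{(\alpha)}}|$ over $\alpha$ and $|z|\le r'$ are $O_P(1)$.

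By Lemma~\ref{lem:compare}, part (b) will follow once we show that each fixed Taylor coefficient of $\log F_{\bM^{(\alpha)}}-\log\Pi_{\bM^{(\alpha)}}$ has supremum $o_P(1)$ over $\alpha$. Near $z=0$ we have
\begin{equation}\label{eq:logs}
\log F_M=-\sum_{m\ge2}\frac{\tr K(z)^m}m,\qquad
\log\Pi_M=-\sum_{m\ge2}\frac1m\sum_C|C|\,(z^{|C|}M_C)^m .
\end{equation}

\emph{Step 2: truncation.} Let $\bM'$ be the truncated matrix off $A$, and let it equal $\bM$ on $A$. For fixed $k$, we claim that $\sum_\gamma\E|\bM_\gamma-\bM'_\gamma|^2=o(1)$, where the sum is over lassos of length $k$.

Class (I) contributes $O(\eta)$ by \eqref{eq:trunc}. Class (III) contributes $O(T^{2\ell}/n)$, by Step 1 applied to both $\bM$ and $\bM'$. In class (II), apply \eqref{eq:trunc} to the stem. The term in which $s''$ falls on the stem edge touching the loop is $O(\sqrt\eta)$, by the third condition on plantings. The other terms are $O(\eta)$. This proves the claim.

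Consequently each $K_{k,j}$, and each vector $(\bM_C)_{|C|=k}$, changes by $o_P(1)$ in Euclidean norm when $\bM$ is replaced by $\bM'$. The trace of a product of two or more matrices is at most the product of their Frobenius norms in modulus. So each coefficient in \eqref{eq:logs} changes by $o_P(1)$, uniformly in $\alpha$, and we may work with $\bM'$.

\emph{Step 3: the coefficients.} The trace $\tr K^m=\tr(LN)^m$ is the total weight of the sequences of $m$ lassos whose concatenation is a closed walk that never backtracks, even cyclically. The graph of such a walk is connected and has minimum degree at least $2$. So it is either a cycle or has more edges than vertices.

In the first case the walk runs around a directed cycle $C$, and each lasso is exactly one turn. There are $|C|$ starting points. These terms therefore sum to $\sum_C|C|(z^{|C|}M_C)^m$, and they cancel against $\log\Pi_M$.

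The coefficient of $z^q$ in $\log F_M-\log\Pi_M$ thus involves only walks of length $q$ of the second kind, each arising from at most $2^q$ sequences of lassos. Group these by $m$ and by the number of steps off $A$, which determines the power of $\alpha$. There are $O(1)$ groups, and each has sum $o_P(1)$ by Lemma~\ref{lem:tangle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wigner}(c)]
Take $r$, $r'$, and $\mathcal E_\ell$ as in Section~\ref{sec:girko}. Fix $\ell$, put $\Lambda=\ell r'^{-\ell}$, and take $\delta$ from Lemma~\ref{lem:match}.

We first show that on $\mathcal E_\ell$, outside an event of probability $o(1)$, the heavy cycles form a planting. A heavy cycle has $|\bM_C|>1$. Markov's inequality gives the following bounds for heavy cycles of length at most $\ell$.
\begin{itemize}
\item One of them has an entry larger than $T$ with probability $O(\eta)$, by the count after \eqref{eq:trunc}.
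\item At most $\sqrt\eta\,n$ vertices $i$ have $\sum_js''_{ij}>\sqrt\eta$. One of the cycles visits such a vertex with probability $O(\sqrt\eta)$.
\item Suppose two of them have entries bounded by $T$, have different undirected edge sets, and share a vertex. Their union $G$ has more edges than vertices, and $\prod_{e\in G}|\bM_e|\ge T^{-\ell}$. Such a graph exists with probability $O(T^{2\ell}/n)$.
\end{itemize}

Next, consider the event that the heavy cycles form a planting for which the conclusion of Proposition~\ref{prop:planted}(b) fails. Sum over the possible edge sets $A$, and condition only on the entries in $A$. By the uniformity in the proposition and by \eqref{eq:cycles}, this event has probability at most
\[
o(1)\cdot\sum_A\Pr[\text{all cycles of $A$ are heavy}]\le o(1)\cdot\prod_C\big(1+r'^{2|C|}s_C\big)=o(1).
\]

Suppose finally that $\mathcal E_\ell$ holds, that the heavy cycles form a planting $A$, and that the conclusion of Proposition~\ref{prop:planted}(b) holds for $A$. For every $\alpha$, the zeros of $\Pi_{\bM^{(\alpha)}}$ in $|z|<r'$ are the same set of at most $\ell$ points, namely those coming from heavy cycles. By Lemma~\ref{lem:identity}, each zero of $f_\alpha(z)=\det(I-zB_{\bM^{(\alpha)}})$ is a zero of $F_{\bM^{(\alpha)}}$. So Lemma~\ref{lem:match} applies to $(f_\alpha)$.

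We have $f_1(z)=\det(I-zB_{\bM})$. The matrix $\bM^{(0)}$ is supported on disjoint cycles, so $f_0(z)=\prod_{C\text{ heavy}}(1-z^{|C|}\bM_C)$. All other points of $\cyc(\bM)$ have modulus at most $1/r'<1+\eps$. Hence $\spec(B_{\bM})$ and $\cyc(\bM)$ are $\eps$-close. Let $n\to\infty$ and then $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:whp}]
Part (a) follows directly from Theorems~\ref{thm:girko}(b) and~\ref{thm:wigner}(c).

For (b), a cycle with $|\bM_C|>(t+\eps)^{|C|}$ contains an entry of modulus larger than $t$. Hence
\[
\Pr[\rho_{\cyc}(\bM)>t+\eps]\le\sum_k(1+\eps)^{-2k}\sum_{|C|=k}\E\Big[|\bM_C|^2\,\one\big\{\max_{e\in C}|\bM_e|>t\big\}\Big].
\]
The inner sum is at most $\kappa/k$. It tends to $0$ for each $k$, by the count after \eqref{eq:trunc} with $T=t$. Dominated convergence and (a) give (b).

For (c), let $1<t'<t$. The events $\{|\bM_C|\le t'^{|C|}\}$ are decreasing in the independent variables $|\bM_e|$. Harris's inequality \cite{Har60} says that such events are positively correlated. Together with Markov's inequality, it gives
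\[
\Pr[\rho_{\cyc}(\bM)\le t']\ge\prod_C\big(1-t'^{-2|C|}s_C\big),
\]
where in the Wigner case we keep one orientation of each cycle. Since $\max_Cs_C\to0$, the stated bounds follow from \eqref{eq:cycles} and (a) as $t'\uparrow t$.

For sharpness, let $t'>t$. Let each entry be $\pm t'$ with probability $1/(2nt'^2)$ each, and $0$ otherwise. Then $\rho_{\cyc}(\bM)=t'$ whenever the support contains a cycle. The numbers of cycles of fixed lengths in this random graph converge to independent Poisson variables (see \cite{Bol01,Cos23}). The mean for length $k$ is $t'^{-2k}/k$ in the directed case and $t'^{-2k}/(2k)$ in the undirected case. By (a), $\limsup_n\Pr[\rho(\bZ)\le t]$ is at most the stated bound evaluated at $t'$ with $\kappa=1$. Let $t'\downarrow t$.
\end{proof}

\section{On the norm of Wigner matrices}\label{sec:norm}

Applying Lemma~\ref{lem:ib} directly to $\bM/t$ incurs a loss from large entries. We instead apply it to a matrix whose entries are bounded nonlinear functions of those of $\bM$. These entries are not centered, and the next lemma lets us absorb their mean.

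\begin{lemma}\label{lem:iso}
Fix $t_1\ge1$ and $r<1/t_1$, and consider Wigner matrices with $|\bM_{ij}|\le t_1$. With probability $1-o(1)$ we have $\rho(B_{\bM})<1/r$. Moreover, for any deterministic unit vectors $u,v\in\C^n$,
\[
\sup_{|z|\le r}|u^*\Gamma_{\bM}(z)v|=O_P(n^{-1/2}).
\]
\end{lemma}
\begin{proof}
Take $r<r_1<r'<1/t_1$. The sequence is tame, and $\Pi_{\bM}$ has no zeros in $|z|<r'$. Apply Proposition~\ref{prop:planted} with $A=\emptyset$. With probability $1-o(1)$, the function $F_{\bM}$ has no zeros in $|z|\le r_1$, which gives the first claim. Its maximum modulus $\Xi$ on this disk is $O_P(1)$.

Harnack's inequality for the nonnegative harmonic function $\log(\Xi/|F_{\bM}|)$ shows that $\sup_{|z|\le r}1/|F_{\bM}(z)|=O_P(1)$. By Lemma~\ref{lem:carleman}, $\sup_{|z|\le r}\|(I-K(z))^{-1}\|=O_P(1)$.

Pad $u$ and $v$ with zeros on $\vec E$. Lemma~\ref{lem:identity} gives
\[
u^*\Gamma_{\bM}v=u^*Pv+u^*Kv+u^*K(I-K)^{-1}(Kv+Pv).
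\]
An edge set of size $k$ is shared by at most $2k$ lassos and at most $2$ paths. The paths of length $k$ between two given vertices have total variance at most $\kappa/n$. So \eqref{eq:orth}, \eqref{eq:Kk}, and \eqref{eq:lassos} give
\[
\E\|u^*K_k\|_2^2\le\frac{4\kappa k^2}n,\qquad\E|u^*P_kv|^2\le\frac{2\kappa}n,\qquad\E\|P_kv\|_2^2\le4 .
\]
Summing over $k$ with weights $r^k$, we find that $u^*K$ and $u^*Pv$ are $O_P(n^{-1/2})$, while $Kv$ and $Pv$ are $O_P(1)$, uniformly on $|z|\le r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
We argue along an arbitrary sequence of Wigner matrices, which gives the uniformity.

Let $t>1$ and $x=\bM/t$. If $|x_{ij}|<1$, let $a_{ij}$ be the solution of $a_{ij}/(1-|a_{ij}|^2)=x_{ij}$ in the unit disk. Otherwise, let $a_{ij}=0$. In both cases
\[
|a_{ij}|\le\min\{|x_{ij}|,0.62\},\qquad|a_{ij}-x_{ij}|\le|x_{ij}|^2,\qquad
h(a_{ij})\preceq\begin{pmatrix}|x_{ij}|^2&-x_{ij}\\-\bar x_{ij}&|x_{ij}|^2\end{pmatrix}.
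\]
For the last inequality when $|x_{ij}|<1$, the off-diagonal entries agree and the diagonal entries of $h(a_{ij})$ equal $|a_{ij}||x_{ij}|$. When $|x_{ij}|\ge1$, the matrix on the right is positive semidefinite. Summing over edges,
\begin{equation}\label{eq:Ha}
H(a)\preceq I+D/t^2-\bM/t .
\end{equation}

Put $m=\E a$ and $b=a-m$. Since $x$ is centered, $|m_{ij}|\le s_{ij}/t^2$. Hence $\|m\|\le t^{-2}$ and $\|m\|_F^2\le\kappa$. Also, $tb$ is a Wigner matrix, and $|b_{ij}|\le\frac23$ once $n\ge25\kappa$.

On $|w|\le\frac23$, the function $h(w)$ minus its linear part has derivative $O(|w|)$. Therefore
\[
\|H(a)-H(b)+m\|\le O(1)\cdot\max_i\sum_j(|a_{ij}|+|m_{ij}|)|m_{ij}|\le\frac\xi{t^2},
\]
where
\[
\xi=\frac{O(1)}n\Big(1+\max_i\sum_j\min\{1,|\bM_{ij}|\}\Big)
\]
does not depend on $t$. Since $\E|\bM_{ij}|\le\sqrt{\kappa/n}$, Hoeffding's inequality and a union bound give $\xi=o_P(1)$. Combining with \eqref{eq:Ha},
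\begin{equation}\label{eq:Mbound}
\bM\preceq(t+\xi)I+D/t-t\,(H(b)-m).
\end{equation}

We claim that, with probability $1-o(1)$, we have $t(H(b)-m)\succeq-\eps I$ for all $t$ in the grid $\{1+j\eps:j\ge1\}$. Fix $t_0\ge1/\eps$.

\medskip\noindent\textbf{Case $t\ge t_0$.}
Theorem~\ref{thm:wigner}(b) applied to $tb$ gives $\Pr[\rho(B_b)\ge1]=O(t^{-6})$. If $\rho(B_b)<1$, then $H(b)\succ0$ by Lemma~\ref{lem:ib}, and so $t(H(b)-m)\succeq-I/t\succeq-\eps I$. The total failure probability over these grid points tends to $0$ as $t_0\to\infty$, uniformly in $n$.

\medskip\noindent\textbf{Case $t<t_0$.}
There are finitely many such grid points, so we fix one. Let $m_+=\sum_i\mu_iu_iu_i^*$ be the part of the spectral decomposition of $m$ with eigenvalues $\mu_i>\eps/t$. It is deterministic, has rank at most $\kappa t^2/\eps^2$, and satisfies $m\preceq m_++(\eps/t)I$.

Apply Lemma~\ref{lem:iso} to $tb$, with $t_1=\max\{1,2t/3\}$ and $r=1/t$. Together with Lemma~\ref{lem:ib}, it shows that $H(b)\succ0$ with probability $1-o(1)$, and that $u_i^*H(b)^{-1}u_j=\one\{i=j\}+o_P(1)$. Consequently
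\[
\big\|m_+^{1/2}H(b)^{-1}m_+^{1/2}\big\|\le t^{-2}+o_P(1).
\]
With probability $1-o(1)$ this norm is less than $1$, which means that $H(b)\succeq m_+$. Letting $n\to\infty$ and then $t_0\to\infty$ proves the claim.

\medskip
For arbitrary $t\ge1$, apply \eqref{eq:Mbound} at a grid point in $[t,t+\eps]$. With probability $1-o(1)$, this gives $\bM\preceq(t+3\eps)I+D/t$ for all $t\ge1$. The same argument applies to $-\bM$, and we then replace $\eps$ by $\eps/3$. Finally, monotonicity of eigenvalues bounds the $k$-th largest eigenvalue of $\pm\bM$ by $t+\eps+R_k^2/t$. Take $t=\max\{1,R_k\}$.
\end{proof}

Lemma~\ref{lem:iso} also shows that a single entry of order $\sqrt n$ can create outliers that no cycle accounts for.

\begin{proposition}\label{prop:wild}
There are Wigner matrices with $s_{ij}=\frac1n$ for all $i\ne j$ such that, with probability bounded away from $0$ as $n\to\infty$, we have $\rho_{\cyc}(\bM)<1$ and $\rho(B_{\bM})>2$.
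\end{proposition}
\begin{proof}
Let $\beta$ be a large constant. Let $\bM=\boldsymbol A+\boldsymbol A'$, where the summands are independent Wigner matrices with symmetrically distributed real entries. An off-diagonal entry of $\boldsymbol A$ has modulus $n^{-1/3}/\sqrt2$ with probability $n^{-1/3}$, and is $0$ otherwise. An off-diagonal entry of $\boldsymbol A'$ has modulus $\beta\sqrt n$ with probability $1/(2\beta^2n^2)$, and is $0$ otherwise.

With probability bounded away from $0$, exactly one edge is nonzero in $\boldsymbol A'$. Condition on such a value of $\boldsymbol A'$, say with $\boldsymbol A'_{12}=w=\pm\beta\sqrt n$. With probability $1-o(1)$ we have $\boldsymbol A_{12}=0$. Every cycle then has weight at most $\beta n^{-1/6}$ in modulus, so $\rho_{\cyc}(\bM)<1$ for large $n$.

Let $\Gamma^\circ$ be the $2\times2$ corner of $\Gamma_{\boldsymbol A}$ on the indices $1,2$, and let $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For real $y$ we have $I+h(y)=(I+y\sigma)^{-1}$. So Lemma~\ref{lem:ib} for small real $z$, followed by analytic continuation, gives
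\[
\varphi(z):=\frac{\det(I-zB_{\bM})}{\det(I-zB_{\boldsymbol A})}=\det\big(I-zw\sigma\Gamma^\circ(z)\big)=1-2w(\boldsymbol A^2)_{12}\,z^3+O(z^4).
\]
By Lemma~\ref{lem:iso}, with probability $1-o(1)$ the function $\varphi$ is holomorphic on $|z|\le\frac12$ and bounded there by $(1+\beta\Xi)^2$, where $\Xi=O_P(1)$ does not depend on $\beta$.

If $\varphi$ has no zero in $|z|<\frac12$, the Borel--Carath\'eodory inequality for $\log\varphi$ bounds $|2w(\boldsymbol A^2)_{12}|$ by an absolute constant times $\log(1+\beta\Xi)$. On the other hand, $2w(\boldsymbol A^2)_{12}/\beta$ converges in law to a standard Gaussian, by Lindeberg's central limit theorem. So for large $\beta$ and $n$, with conditional probability at least $\frac12$, the function $\varphi$ vanishes somewhere in $|z|<\frac12$. In that case $\rho(B_{\bM})>2$.
\end{proof}

\begin{thebibliography}{BGBK20}

\bibitem[ADK21]{ADK21}
J.~Alt, R.~Ducatez, and A.~Knowles.
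Extremal eigenvalues of critical Erd\H{o}s--R\'enyi graphs.
\emph{Annals of Probability}, 49, 2021.

\bibitem[Ahl79]{Ahl79}
L.~V. Ahlfors.
\emph{Complex Analysis}. McGraw-Hill, third edition, 1979.

\bibitem[BCG22]{BCG22}
C.~Bordenave, D.~Chafa\"i, and D.~Garc\'ia-Zelada.
Convergence of the spectral radius of a random matrix through its characteristic polynomial.
\emph{Probability Theory and Related Fields}, 182, 2022.

\bibitem[BGBK20]{BGBK20}
F.~Benaych-Georges, C.~Bordenave, and A.~Knowles.
Spectral radii of sparse random matrices.
\emph{Annales de l'Institut Henri Poincar\'e, Probabilit\'es et Statistiques}, 56(3):2141--2161, 2020.

\bibitem[BLM18]{BLM18}
C.~Bordenave, M.~Lelarge, and L.~Massouli\'e.
Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs.
\emph{Annals of Probability}, 46(1):1--71, 2018.

\bibitem[BLR25]{BLR25}
F.~Bencs, K.~Liu, and G.~Regts.
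On zeros and algorithms for disordered systems: mean-field spin glasses.
arXiv:2507.15616, 2025.

\bibitem[Bol01]{Bol01}
B.~Bollob\'as.
\emph{Random Graphs}. Cambridge University Press, second edition, 2001.

\bibitem[Cos23]{Cos23}
S.~Coste.
Sparse matrices: convergence of the characteristic polynomial seen from infinity.
\emph{Electronic Journal of Probability}, 28, 2023.

\bibitem[Fri08]{Fri08}
J.~Friedman.
\emph{A proof of Alon's second eigenvalue conjecture and related problems}.
American Mathematical Society, 2008.

\bibitem[Har60]{Har60}
T.~E. Harris.
A lower bound for the critical probability in a certain percolation process.
\emph{Proceedings of the Cambridge Philosophical Society}, 56, 1960.

\bibitem[HL25]{HL25}
W.~Hachem and M.~Louvaris.
On the spectral radius and the characteristic polynomial of a random matrix with independent elements and a variance profile.
arXiv:2501.03657, 2025.

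\bibitem[HMY24]{HMY24}
J.~Huang, T.~McKenzie, and H.-T. Yau.
Ramanujan property and edge universality of random regular graphs.
arXiv:2412.20263, 2024.

\bibitem[Mas14]{Mas14}
L.~Massouli\'e.
Community detection thresholds and the weak Ramanujan property.
In \emph{Proceedings of the 46th ACM Symposium on Theory of Computing}, 2014.

\bibitem[MR25]{MR25}
S.~Mohanty and A.~Rajaraman.
Eigenvalue bounds for random matrices via zerofreeness.
arXiv:2509.25471, 2025.

\bibitem[Seg00]{Seg00}
Y.~Seginer.
The expected norm of random matrices.
\emph{Combinatorics, Probability and Computing}, 9, 2000.

\bibitem[Sim05]{Sim05}
B.~Simon.
\emph{Trace Ideals and Their Applications}. American Mathematical Society, second edition, 2005.

\bibitem[SM22]{SM22}
L.~Stephan and L.~Massouli\'e.
Non-backtracking spectra of weighted inhomogeneous random graphs.
\emph{Mathematical Statistics and Learning}, 5:201--271, 2022.

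\bibitem[TY21]{TY21}
K.~Tikhomirov and P.~Youssef.
Outliers in spectrum of sparse Wigner matrices.
\emph{Random Structures \& Algorithms}, 58, 2021.

\bibitem[WF09]{WF09}
Y.~Watanabe and K.~Fukumizu.
Graph zeta function in the Bethe free energy and loopy belief propagation.
In \emph{Advances in Neural Information Processing Systems}, 2009.

\end{thebibliography}

\end{document}
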